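\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tmu}{\widetilde{\mu}}

\begin{document}

\title[The critical cluster count of the GFF]{Limit theorems for the number of critical clusters of the Gaussian free field}
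\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of level-set clusters of the Gaussian free field in a large box, with emphasis on the critical level. On the metric graph of $\Z^d$ we find the variance and the limit law of this number at every level and in every dimension $d \ge 3$. At criticality the limit is Gaussian if $d \ge 4$ and non-Gaussian if $d = 3$. We also prove that the cluster density is singular at the critical level, and that for $d = 3,4,5$ the singularity has the exponent predicted by hyperscaling.

On the lattice $\Z^3$ we show that the cluster density is twice continuously differentiable across the critical level. We extend the Gaussian and non-Gaussian limit theorems of McAuley and Muirhead to that level, unless the first two derivatives of the density both vanish there. The lattice results use no estimates from percolation theory.
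\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be the \textit{Gaussian free field} (GFF) on $\Z^d$, $d \ge 3$. This is the centred Gaussian field with $\E[f(x)f(y)] = G(x-y)$, where $G$ is the Green's function of simple random walk. Its correlations decay slowly: in terms of the Euclidean norm $|\cdot|_2$,
\begin{equation}
\label{e:g}
G(x) = c_d |x|_2^{2-d} + O\big(|x|_2^{-d}\big),
\end{equation}
see \cite[Theorem 4.3.1]{ll10}.

\smallskip
For each level $\ell \in \R$ the field defines two standard percolation models. In the \textit{lattice model} an edge $xy$ is open if $f(x)$ and $f(y)$ lie on the same side of $\ell$. In the \textit{metric graph model} \cite{lup16} one interpolates $f$ along each edge by a Brownian bridge of duration $2d$, and the edge is open if the interpolated field avoids $\ell$. Given $f$, the edges of this second model are independent, and $e = xy$ is open with probability
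\begin{equation}
\label{e:pe}
q_e = 1 - \exp\Big( - \tfrac1d \big( (f(x)-\ell)(f(y)-\ell) \big)_+ \Big).
\end{equation}
In either model the \textit{clusters} are the vertex sets of the connected components of the open graph. The lattice model has two critical levels $\pm\ell_c$, with $0 < \ell_c < \infty$ \cite{rs13,dpr18}. The metric graph model has the single critical level $0$, at which its clusters are those of a loop soup \cite{lup16}.

\smallskip
For $R \in \N$ let $\Lambda_R = [-R,R]^d \cap \Z^d$. The \textit{cluster count} $N_R(\ell)$ is the number of clusters of the lattice model that are contained in $\Lambda_{R-1}$. Its mean is asymptotic to $\mu(\ell)|\Lambda_R|$, where
\[ \mu(\ell) = \E\big[ |C_0(\ell)|^{-1} \big] \]
is the \textit{cluster density}. Here $C_x(\ell)$ is the cluster of $x$, and $1/\infty = 0$. We write $\tN_R(\ell)$ and $\tmu(\ell)$ for the same quantities in the metric graph model.

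\smallskip
McAuley and Muirhead \cite{mm25} found the variance and the limit law of $N_R(\ell)$ for all $\ell \neq \pm\ell_c$. Both are governed by the first non-vanishing derivative of $\mu$ at $\ell$, and a non-Gaussian limit is possible only if $d = 3$. Their proof needs finite clusters to have rapidly decaying diameter, and they asked what happens at the critical level. We answer this question completely in the metric graph model. In the three-dimensional lattice model we answer it up to one degenerate case.

\subsection{Limit theorems at the critical level}
The fluctuations will be described in terms of the sums
\[ S_R = \sum_{x \in \Lambda_R} f(x) \qquad \text{and} \qquad W_R = \sum_{x \in \Lambda_R} \big( f(x)^2 - G(0) \big). \]
If $d = 3$ then $(R^{-5/2} S_R, R^{-2} W_R)$ converges in law to a pair $(Y_1,Y_2)$, consisting of the integrals over $[-1,1]^3$ of a continuum GFF and of its Wick square (Lemma \ref{l:sw}). The variable $Z' = Y_2/\sqrt{\Var[Y_2]}$ has an order-$2$ Hermite (or Rosenblatt-type) distribution, which is neither Gaussian nor symmetric. We write $Z$ for a standard Gaussian variable and $\Rightarrow$ for convergence in law.

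\begin{theorem}
\label{t:metric}
Let $d \ge 3$ and $\ell \in \R$. As $R \to \infty$,
\[ \frac{\tN_R(\ell) - \E[\tN_R(\ell)]}{\sqrt{\Var[\tN_R(\ell)]}} \quad \Longrightarrow \quad \begin{cases} -Z' & \text{if } d = 3 \text{ and } \ell = 0, \\ Z & \text{otherwise.} \end{cases} \]
\end{theorem}

Thus in three dimensions the fluctuations are non-Gaussian exactly at the critical point. In Bernoulli percolation, by contrast, they are Gaussian at every parameter \cite{pen01,zha01}.

We can also describe the passage between the two laws. Let $\Gamma$ be the capacity of the level-$0$ cluster of the origin, viewed as a subset of the metric graph (see Section \ref{ss:metricdensity}), and set
\[ \kappa = \E\big[ \Gamma / |C_0(0)| \big] \in (0,\infty). \]
We shall see that $\tmu''(0) = -\kappa$.

\begin{theorem}
\label{t:window}
Let $d = 3$, $\lambda \in \R$ and $\ell_R = \lambda R^{-1/2}$. As $R \to \infty$,
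\[ R^{-2} \big( \tN_R(\ell_R) - \E[\tN_R(\ell_R)] \big) \quad \Longrightarrow \quad \kappa \big( \lambda Y_1 - \tfrac12 Y_2 \big). \]
\end{theorem}

Far less is known about the critical lattice model. As far as we know, it is open even whether $\{f > \ell_c\}$ has an infinite component when $d = 3$. The next result holds however this question is resolved.

\begin{theorem}
\label{t:lattice}
Let $d = 3$. Then $\mu$ is twice continuously differentiable on $\R$. For every $\ell \in \R$, including $\ell = \pm\ell_c$,
\begin{equation}
\label{e:expansion}
R^{-2}\Big( N_R(\ell) - \E[N_R(\ell)] + \mu'(\ell) S_R - \tfrac12 \mu''(\ell) W_R \Big) \to 0 \qquad \text{in } L^2.
\end{equation}
Consequently
\[ \frac{N_R(\ell) - \E[N_R(\ell)]}{\sqrt{\Var[N_R(\ell)]}} \quad \Longrightarrow \quad \begin{cases} Z & \text{if } \mu'(\ell) \neq 0, \\ \mathrm{sgn}(\mu''(\ell))\, Z' & \text{if } \mu'(\ell) = 0 \text{ and } \mu''(\ell) \ne 0. \end{cases} \]
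\end{theorem}

\subsection{Order of the fluctuations}
As in \cite{mm25}, define positive constants $\beta_{d,k}$ by $\Var[S_R] \sim \beta_{d,1} R^{d+2}$ and
\begin{equation}
\label{e:vr}
V_R := \Var[W_R] = 2\sum_{x,y \in \Lambda_R} G(x-y)^2 \sim \begin{cases} 2\beta_{3,2} R^4 & \text{if } d = 3, \\ 2\beta_{4,2} R^4 \log R & \text{if } d = 4. \end{cases}
\end{equation}
If $d \ge 5$ then $V_R = O(R^d)$.

\begin{theorem}
\label{t:varmetric}
Let $d \ge 3$. If $\ell \neq 0$ then $\tmu'(\ell) \neq 0$ and $\Var[\tN_R(\ell)] \sim \beta_{d,1} \tmu'(\ell)^2 R^{d+2}$. At the critical level there are constants $\sigma_d > 0$ such that
\[ \Var[\tN_R(0)] \sim \begin{cases} \frac12 \beta_{3,2} \kappa^2 R^4 & \text{if } d = 3, \\ \frac12 \beta_{4,2} \kappa^2 R^4 \log R & \text{if } d = 4, \\ \sigma_d^2 R^d & \text{if } d \ge 5. \end{cases} \]
\end{theorem}

In the lattice model, let $N_R^+(\ell)$ and $N_R^-(\ell)$ count only the clusters of $\{f > \ell\}$ and $\{f < \ell\}$ respectively, and let $\mu^\pm$ be their densities.

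\begin{theorem}
\label{t:varlattice}
Let $d = 3$ and $\ell \in \R$. As $R \to \infty$,
\[ \Var[N_R(\ell)] = \begin{cases} \big( \beta_{3,1} \mu'(\ell)^2 + o(1) \big) R^5 & \text{if } \mu'(\ell) \ne 0, \\ \big( \frac12 \beta_{3,2} \mu''(\ell)^2 + o(1) \big) R^4 & \text{if } \mu'(\ell) = 0. \end{cases} \]
This statement and Theorem \ref{t:lattice} also hold for $(N_R^\pm, \mu^\pm)$. At least one of $N_R(\ell_c)$ and $N_R^+(\ell_c)$ has variance of order $R^5$ and a Gaussian limit.
\end{theorem}

At $\ell = \ell_c$ the first case shows that the variance lower bound proved in \cite{mm25} is sharp, which answers a question from that paper for $d = 3$.

Our lattice results fall short of a full classification. We cannot decide whether $\mu'(\ell_c)$ vanishes. If $\mu'(\ell_c) = \mu''(\ell_c) = 0$ we obtain only $\Var[N_R(\ell_c)] = o(R^4)$, and no limit law. The conjecture in \cite{mm25} that $\mu$ has no degenerate critical points would exclude this case.

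\begin{question}
In dimension $d=3$, can one rule out that $\mu'(\ell_c) = \mu''(\ell_c) = 0$? Is $\mu$ three times differentiable at $\ell_c$?
\end{question}

\subsection{Singularity of the cluster density}
The cluster density plays the role of a free energy in percolation. Since the work of Sykes and Essam \cite{se64} it has been expected to be singular at the critical point. Below dimension six, hyperscaling predicts that the singular part has exponent $d\nu$, where $\nu$ is the correlation length exponent; see \cite[Chapters 4 and 9]{gri99}. For the GFF the relevant value is $\nu = 2/(d-2)$ \cite{dpr23}. We confirm this prediction on the metric graph. Below, $\Theta(s)$ denotes a quantity lying between two positive multiples of $s$.

\begin{theorem}
\label{t:sing}
Let $d \ge 3$. The function $\tmu$ is twice continuously differentiable on $\R$, but is not smooth at $0$. As $\ell \to 0$,
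\[ \tmu(\ell) - \tmu(0) + \tfrac12 \kappa \ell^2 = \begin{cases} \kappa' \ell^4 - \Theta\big( \ell^6 \log \frac{1}{|\ell|} \big) & \text{if } d = 3, \\ \Theta\big( \ell^4 \log \frac{1}{|\ell|} \big) & \text{if } d = 4, \\ \Theta\big( |\ell|^{10/3} \big) & \text{if } d = 5, \\ |\ell|^{3+o(1)} & \text{if } d = 6, \\ \Theta\big( |\ell|^3 \big) & \text{if } d \ge 7, \end{cases} \]
where in the first case $\kappa' = \frac18 \E[\Gamma^2/|C_0(0)|] < \infty$.
\end{theorem}

The logarithms for $d = 3,4$ arise because $d\nu$ is then an even integer. We are not aware of an earlier proof of this singularity for a percolation model in dimension $3$, $4$ or $5$.

\subsection{Related work}
For Bernoulli percolation, the central limit theorem for the cluster count is due to Cox and Grimmett \cite{cg84} away from criticality, and to Penrose \cite{pen01} and Zhang \cite{zha01} at criticality. Aizenman, Kesten and Newman \cite{akn87} proved that the density is continuously differentiable, and Kesten \cite{kes82} obtained a second derivative in the plane. For smooth Gaussian fields, central limit theorems under fast correlation decay appear in \cite{bmm24,mca26}, and variance bounds under slow decay in \cite{bmm22,bmm23}.

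\smallskip
For the lattice GFF, Panagiotis and Severo \cite{ps22} showed that $\mu$ is analytic away from $\pm\ell_c$. Like \cite{mm25}, they rely on the sharpness of the phase transition \cite{dgrs23}. At the critical level, \cite{mm25} proved that $\mu$ is continuously differentiable and that the variance has order between $R^d$ and $R^{d+2}$.

\smallskip
The metric graph model is partly solvable. Lupu \cite{lup16} computed its critical two-point function. Drewitz, Pr\'evost and Rodriguez \cite{dpr22,dpr23} computed the law of the cluster capacity, following earlier work in \cite{lw18,dw20}. Sharp one-arm estimates were obtained in \cite{cd23,cd24,dpr24}, and \cite{cd26,dpr26} study scaling limits of the critical clusters. Theorem \ref{t:inputs} lists the results that we use.

\subsection{Strategy of the proof}

\subsubsection*{Decomposition by scale}
The approach of \cite{mm25} is to expand the whole count in Wiener chaos and to localise each coefficient using arm estimates. We first split the count according to the dyadic diameter $r$ of the clusters. The part at scale $r$ is a sum of functionals of boxes of side comparable to $r$. The correlation between two such boxes depends only on their distance in units of $r$, so all scales can be treated by a single estimate.

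\subsubsection*{Removing the response to a shift}
The strongest correlation between distant boxes passes through one Gaussian variable in each box, the one that detects a constant shift of the field. From each box functional we subtract the linear and quadratic sums of $f$ that respond to this shift in the same way up to second order. What remains has much smaller correlations (Proposition \ref{p:cov}). Summed over boxes and scales, the subtracted terms give $-\mu' S_R + \frac12 \mu'' W_R$.

\subsubsection*{Summing over scales}
A cluster of diameter $r$ has more than $r$ vertices. In dimension three this trivial fact is just enough to make the total remainder $o(R^2)$. It is not quite enough to sum the contributions to $\mu''$. For that we use that a connected subset of $\Z^3$ with $n$ points has capacity $O(n/\log n)$, together with a Gaussian version of the large deviation estimate of \cite{akn87}. Controlling level derivatives by the capacity of the cluster is an idea that we take from \cite{ps22,dpr23}.

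\subsubsection*{The metric graph}
Here a change of measure formula from \cite{dpr23} shows that $\tmu$ is a Laplace transform in the variable $\ell^2/2$. This gives the non-vanishing of $\tmu'(\ell)$ for $\ell \ne 0$ and of $\tmu''(0)$. It also reduces Theorem \ref{t:sing} to counting critical clusters of large capacity.

\subsection{Outline of the paper}
Section \ref{s:cov} contains the covariance estimate, and Section \ref{s:scale} applies it to the cluster count. Section \ref{s:density} treats the two cluster densities and proves Theorem \ref{t:sing}. Section \ref{s:var} gives two variance bounds that are needed for $d \ge 5$. The remaining theorems are proved in Section \ref{s:main}. Appendix \ref{a:local} collects standard limit theorems for local functionals.

Throughout, $|x|$ and $\diam$ refer to the sup-norm on $\Z^d$, and $\|X\|$ is the $L^2$ norm of a random variable. Constants $c, C > 0$ may change from line to line, and depend only on $d$ unless we indicate otherwise.

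\medskip
\section{Covariance bounds for functionals of distant boxes}
\label{s:cov}

We construct both models from one Gaussian family. Let $(\xi_e)$ be independent standard Gaussian variables indexed by the edges and independent of $f$. Let $U_e = \Psi(|\xi_e|)$, where $\Psi(t) = \P[|Z| \le t]$, so that $U_e$ is uniform on $[0,1]$. We realise the metric graph model by declaring $e$ open when $U_e < q_e$. In both models, adding a constant $h$ to $f$ has the same effect as replacing $\ell$ by $\ell - h$.

For finite $K \subset \Z^d$, let $H_K$ be the linear span of the variables $f(x)$, $x \in K$, and $\xi_e$, $e \subset K$. Let $\mathcal{F}_K$ be the $\sigma$-algebra they generate.

\subsection{Preliminaries: capacity and constant shifts}
Let $e_K(x)$ be the probability that simple random walk from $x \in K$ never returns to $K$, and let $\capa(K) = \sum_{x \in K} e_K(x)$. Recall that
\begin{equation}
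\label{e:eq}
\sum_{x \in K} e_K(x) G(x-y) = 1, \qquad y \in K.
\end{equation}
Capacity is increasing in $K$, and satisfies $\capa(K) \le |K|$ and $\capa(\Lambda_r) \le C r^{d-2}$ for $r \ge 1$ \cite[Section 6.5]{ll10}. By \eqref{e:eq}, the variable
\[ M_K = \sum_{x \in K} e_K(x) f(x) \]
has variance $\capa(K)$.

\begin{lemma}
\label{l:shift}
For $F \in L^2(\mathcal{F}_K)$ let $m_F(h) = \E[F(f+h,\xi)]$. Then
\[ m_F(h) = \E\big[ F \exp\big( h M_K - \tfrac12 h^2 \capa(K) \big) \big]. \]
In particular $m_F$ is smooth, $m_F'(0) = \E[F M_K]$ and $m_F''(0) = \E[F (M_K^2 - \capa(K))]$.
\end{lemma}

\begin{proof}
By \eqref{e:eq}, the inverse of the covariance matrix of $f|_K$ sends the constant vector $1$ to $e_K$. Hence the exponential is the density of the law of $(f+h)|_K$ with respect to that of $f|_K$.
\end{proof}

\begin{definition}
We call $F \in L^2(\mathcal{F}_K)$ \textit{flat} if $m_F'(0) = m_F''(0) = 0$, and \textit{even} if it is invariant under $(f,\xi) \mapsto (-f,-\xi)$.
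\end{definition}

\subsection{Linear functionals}
For the rest of the section fix $r \ge 1$ and $x,x' \in \Z^d$, and set
\[ B = x + \Lambda_r, \qquad B' = x' + \Lambda_r, \qquad k = 1 + |x-x'|/r. \]
Write $H_B = H_B^0 \oplus H_B^1$, where $H_B^0$ is spanned by $M_B$ and $H_B^1$ is its orthogonal complement. Split $H_{B'}$ in the same way.

\begin{lemma}
\label{l:linear}
For $i,i' \in \{0,1\}$, $X \in H_B^i$ and $X' \in H_{B'}^{i'}$,
\[ |\E[XX']| \le C k^{-(d-2)-i-i'} \|X\| \|X'\|. \]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality we may assume that $|x - x'| \ge 9r$. The variables $\xi_e$ then do not contribute to $\E[XX']$. Deleting them preserves the hypotheses and does not increase the norms. So let $X = \sum_{u \in B} a(u) f(u)$ and $X' = \sum_{v \in B'} a'(v) f(v)$. By \eqref{e:eq} we have $\sum_u a(u) = \E[X M_B]$, and this vanishes if $i = 1$.

For a function $g$ on $x + \Lambda_{2r}$, let $[g]$ be $r$ times its largest absolute increment along an edge of that box. We claim that
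\begin{equation}
\label{e:dual}
\Big| \sum_{u \in B} a(u) g(u) \Big| \le C r^{(d-2)/2} \|X\| \big( \id_{i=0} |g(x)| + [g] \big).
\end{equation}
If $i = 1$ we may subtract a constant and assume that $g(x) = 0$. Let $\chi : \Z^d \to [0,1]$ be $(1/r)$-Lipschitz, equal to $1$ on $B$, and supported in $x + \Lambda_{2r-1}$. Let $P$ be the transition operator of the walk, and let $Y = \sum_v f(v) \big((I-P)(\chi g)\big)(v)$. Then $\E[f(u) Y] = (\chi g)(u)$, so the sum in \eqref{e:dual} equals $\E[XY]$. Moreover
\[ \|Y\|^2 = \frac{1}{2d} \sum_{\text{edges } uv} \big( (\chi g)(u) - (\chi g)(v) \big)^2 \le C r^{d-2} \big( |g(x)| + [g] \big)^2, \]
which proves \eqref{e:dual}.

By \eqref{e:g}, differences of $G$ of order $n \in \{0,1,2\}$ at a point $w \neq 0$ are $O(|w|^{2-d-n})$. Let $g(u) = \sum_{v} a'(v) G(u-v)$. Apply the analogue of \eqref{e:dual} for $X'$ to the functions $G(u - \cdot)$ and $G(u - \cdot) - G(u' - \cdot)$, where $u$ and $u'$ are neighbours in $x + \Lambda_{2r}$. This gives
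\[ |g(x)| \le C r^{-(d-2)/2} k^{2-d-i'} \|X'\|, \qquad [g] \le C r^{-(d-2)/2} k^{1-d-i'} \|X'\|. \]
Since $\E[XX'] = \sum_u a(u) g(u)$, another use of \eqref{e:dual} finishes the proof.
\end{proof}

\subsection{General functionals}

\begin{proposition}
\label{p:cov}
For $F \in L^2(\mathcal{F}_B)$ and $F' \in L^2(\mathcal{F}_{B'})$,
\[ |\Cov[F,F']| \le C k^{-\gamma} \sqrt{\Var[F] \Var[F']}, \]
where one may take
\[ \gamma = \begin{cases} d-2 & \text{always,} \\ d & \text{if $F$ and $F'$ are flat,} \\ 2d-4 & \text{if $F$ and $F'$ are even,} \\ 2d-2 & \text{if $F$ and $F'$ are flat and even.} \end{cases} \]
\end{proposition}

\begin{proof}
We use standard facts on Wiener chaos from \cite[Chapters 2--4]{jan97}. The projection $Q_n F$ of $F$ onto the $n$-th chaos is represented by a symmetric tensor $A_n \in H_B^{\otimes n}$ with $\|Q_n F\|^2 = n! \|A_n\|^2$. Define $A_n'$ from $F'$ in the same way. If $T : H_{B'} \to H_B$ is the orthogonal projection, then
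\begin{equation}
\label{e:chaos}
\Cov[F,F'] = \sum_{n \ge 1} n! \, \langle A_n, T^{\otimes n} A_n' \rangle.
\end{equation}
Lemma \ref{l:linear} gives $\|T\| \le \min\{1, C k^{2-d}\}$. So for each fixed $n_0$, the terms with $n \ge n_0$ contribute at most $C k^{-n_0(d-2)} \sqrt{\Var[F]\Var[F']}$ in absolute value. Taking $n_0 = 1$ proves the first case. Even functionals have no odd chaos components, so taking $n_0 = 2$ proves the third.

Now suppose that $F$ and $F'$ are flat, and let $n \in \{1,2\}$. Split $H_B^{\otimes n}$ into the orthogonal subspaces $H_B^{i_1} \otimes \dots \otimes H_B^{i_n}$, and do the same for $B'$. By Lemma \ref{l:linear}, the block of $T^{\otimes n}$ between two such subspaces has norm at most
\[ C k^{-n(d-2) - (i_1 + \dots + i_n) - (i_1' + \dots + i_n')}. \]
By Lemma \ref{l:shift}, $n! \langle A_n, M_B^{\otimes n} \rangle = m_F^{(n)}(0) = 0$. Thus $A_n$ has no component with $i_1 = \dots = i_n = 0$, and the same holds for $A_n'$. The $n$-th term of \eqref{e:chaos} therefore decays with exponent $n(d-2)+2$. This is $d$ for $n = 1$ and $2d-2$ for $n = 2$. The second and fourth cases follow, since $3(d-2) \ge d$ and $4(d-2) \ge 2d-2 \ge d$.
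\end{proof}

\medskip
\section{Decomposing the cluster count by scale}
\label{s:scale}

This section applies to both models, so we omit tildes. We also fix the level $\ell$ and often drop it from the notation.

Say that a cluster $K$ has \textit{scale} $j \ge 0$ if $2^j \le \diam(K) + 1 < 2^{j+1}$. Let $N_{R,j}$ be the number of clusters of scale $j$ contained in $\Lambda_{R-1}$, and set
\[ p_j = \P[C_0 \text{ has scale } j], \qquad \mu_j(\ell) = \E\big[ |C_0|^{-1} ; C_0 \text{ has scale } j \big]. \]
Then $\sum_j p_j \le 1$ and $\mu = \sum_j \mu_j$. Each $\mu_j$ is smooth, by Lemma \ref{l:shift}.

Put $r = 2^j$. For $z \in \Z^d$ let $T_z = rz + \{0,\dots,r-1\}^d$ and $B_z = rz + \Lambda_{3r}$, and define
\begin{equation}
\label{e:fz}
F_z = \sum_{x \in T_z} |C_x|^{-1} \id_{C_x \text{ has scale } j}, \qquad a_j = \|F_0\|, \qquad b_j = a_j \big( 1 + r^{-2} V_r^{1/2} \big).
\end{equation}
The variable $F_z$ is $\mathcal{F}_{B_z}$-measurable. A cluster of scale $j$ has at least $r$ vertices, so
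\begin{equation}
\label{e:aj}
a_j \le r^{d-1} \sqrt{p_j}.
\end{equation}
Also $m_{F_z}(h) = r^d \mu_j(\ell - h)$. Lemma \ref{l:shift}, the Cauchy--Schwarz inequality and the bound $\capa(B_z) \le C r^{d-2}$ therefore give
\begin{equation}
\label{e:muj}
|\mu_j'| \le C r^{-(d+2)/2} a_j, \qquad |\mu_j''| \le C r^{-2} a_j.
\end{equation}

\begin{proposition}
\label{p:onescale}
Suppose that $2^j \le 2R$, and let $L_j = 4R/2^j$. Then
\[ \Var\big[ N_{R,j} + \mu_j' S_R - \tfrac12 \mu_j'' W_R \big] \le C b_j^2 L_j^d \log L_j. \]
If $\ell = 0$ the logarithm can be omitted.
\end{proposition}

\begin{proof}
Define $F_z^R$ as in \eqref{e:fz}, with the further condition $C_x \subset \Lambda_{R-1}$. For each $z$ such that $T_z$ meets $\Lambda_R$, let
\[ D_z = F_z^R + \sum_{x \in T_z \cap \Lambda_R} \Big( \mu_j' f(x) - \tfrac12 \mu_j'' \big( f(x)^2 - G(0) \big) \Big). \]
This is $\mathcal{F}_{B_z}$-measurable, and we must bound the variance of $\sum_z D_z$. Since $0 \le F_z^R \le F_z$ and $G \ge 0$, \eqref{e:muj} gives
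\[ \Var[D_z]^{1/2} \le a_j + C r^{(d+2)/2} |\mu_j'| + V_r^{1/2} |\mu_j''| \le C b_j. \]

Call $z$ \textit{interior} if $B_z \subset \Lambda_{R-1}$. In that case $F_z^R = F_z$ and
\[ m_{D_z}(h) = r^d \big( \mu_j(\ell - h) + \mu_j'(\ell) h - \tfrac12 \mu_j''(\ell) h^2 \big), \]
so $D_z$ is flat. By Proposition \ref{p:cov},
\[ \Var\Big[ \sum_{z \text{ interior}} D_z \Big] \le C b_j^2 \sum_{z,z' \text{ interior}} (1 + |z-z'|)^{-d} \le C b_j^2 L_j^d \log L_j. \]
If $\ell = 0$ then $\mu_j' = 0$ by symmetry and $D_z$ is even. The exponent then improves to $2d-2 > d$, and the logarithm disappears.

The remaining indices lie within a bounded distance of the boundary of $[-R/r,R/r]^d$. There are at most $C L_j^{d-1}$ of them, and at most $C s^{d-1}$ in any ball of radius $s \ge 1$. The first case of Proposition \ref{p:cov} shows that their sum has variance at most
\[ C b_j^2 \sum_{z,z' \text{ not interior}} (1+|z-z'|)^{2-d} \le C b_j^2 L_j^d. \qedhere \]
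\end{proof}

In the next section we check, in all the cases we need, that $\mu' = \sum_j \mu_j'$ and $\mu'' = \sum_j \mu_j''$. Given this, consider the remainder
\[ \mathcal{R}_R(\ell) = N_R(\ell) - \E[N_R(\ell)] + \mu'(\ell) S_R - \tfrac12 \mu''(\ell) W_R. \]
As $N_{R,j} = 0$ for $2^j > 2R$, Proposition \ref{p:onescale} and the triangle inequality give
\begin{equation}
\label{e:master}
\|\mathcal{R}_R(\ell)\| \le C \sum_{2^j \le 2R} b_j \big( L_j^d \log L_j \big)^{1/2} + C \sum_{2^j > 2R} \Big( R^{(d+2)/2} |\mu_j'| + V_R^{1/2} |\mu_j''| \Big).
\end{equation}
Again the logarithms can be omitted if $\ell = 0$.

\medskip
\section{The cluster density at criticality}
\label{s:density}

We begin with two elementary capacity bounds. Let $\overline{K}$ be the union of $K$ and its neighbours.

\begin{lemma}
\label{l:cap}
Let $K \subset \Z^d$ be connected, with $n$ points and diameter $D$. Then
\[ \capa(K) \ge \frac{c(D+1)}{\log(D+2)}, \qquad \text{and if } d = 3, \qquad \capa(\overline{K}) \le \frac{Cn}{\log(n+1)}. \]
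\end{lemma}

\begin{proof}
There is a set $A \subset K$ of $D+1$ points on which some coordinate takes consecutive values. Then $\sum_{y \in A} G(x-y) \le C \log(D+2)$ for every $x$. Summing \eqref{e:eq} over $y \in A$ gives the first bound.

Let $d = 3$. The set $\overline{K}$ is connected and has between $n$ and $7n$ points. For $x \in \overline{K}$, the $i$-th closest point of $\overline{K}$ to $x$ is at distance less than $i$. Hence $\sum_{y \in \overline{K}} G(x-y) \ge c \log(n+1)$. Summing \eqref{e:eq} for $\overline{K}$ over $y \in \overline{K}$ gives the second bound.
\end{proof}

\subsection{The lattice model}

\begin{proposition}
\label{p:c2}
Consider the lattice model with $d = 3$. For all $J \ge 2$ and $\ell \in \R$,
\begin{equation}
\label{e:c2}
\sum_{j \ge J} |\mu_j''(\ell)| \le \frac{C \log J}{J}.
\end{equation}
The function $\mu$ is twice continuously differentiable, with $\mu' = \sum_j \mu_j'$ and $\mu'' = \sum_j \mu_j''$.
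\end{proposition}

\begin{proof}
When $C_0 = C_0(\ell)$ is finite, write $M = M_{\overline{C_0}}$ and $\tau = \capa(\overline{C_0})$. The event $\{C_0 = K\}$ belongs to $\mathcal{F}_{\overline{K}}$, so Lemma \ref{l:shift} gives
\begin{equation}
\label{e:tilt}
\P[C_0(\ell - h) = K] = \E\big[ e^{hM - h^2 \tau/2} ; C_0 = K \big]
\end{equation}
for every finite $K$ and $h \in \R$. We differentiate twice at $h = 0$ and sum over $K$, obtaining
\begin{equation}
\label{e:c2sum}
\sum_{j \ge J} |\mu_j''(\ell)| \le \sum_{i \ge J} 2^{-i} \, \E\big[ M^2 + \tau ; A_i \big], \qquad A_i = \{ 2^i \le |C_0| < 2^{i+1} \}.
\end{equation}

By Lemma \ref{l:cap}, on $A_i$ we have $\tau \le t_i := C 2^i / i$. The left side of \eqref{e:tilt} sums to at most $1$ over $K$, so $\E[e^{hM} ; A_i] \le e^{h^2 t_i/2}$ for all $h \in \R$. It follows that
\[ \P[ |M| \ge s, \, A_i ] \le 2 e^{-s^2/(2t_i)}, \qquad s \ge 0. \]
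Splitting at $s^2 = 4 t_i \log i$, we get
\[ \E[M^2 ; A_i] \le 4 t_i (\log i) \P[A_i] + 4 t_i i^{-2}. \]
The $i$-th term in \eqref{e:c2sum} is therefore at most $C ( \P[A_i] \log i + i^{-2} )/i$. Since the events $A_i$ are disjoint, this proves \eqref{e:c2}.

By \eqref{e:aj} and \eqref{e:muj} we also have $|\mu_j'| \le C 2^{-j/2}$. So both series of derivatives converge uniformly on $\R$, and the last statement follows.
\end{proof}

\subsection{The metric graph model}
\label{ss:metricdensity}
Let $\mathcal{K}$ be the closure of the component of the origin in the set where the interpolated field is non-zero. Its vertex set is $C_0(0)$. Capacity extends to compact subsets of the metric graph by means of the associated Brownian motion (see \cite{dpr22}), and we put $\Gamma = \capa(\mathcal{K})$. A path from infinity must visit $\overline{C_0(0)}$ in order to reach $\mathcal{K}$, so
\begin{equation}
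\label{e:gamma}
\capa(C_0(0)) \le \Gamma \le \capa\big(\overline{C_0(0)}\big) \le (2d+1) |C_0(0)|.
\end{equation}
In particular $0 < \kappa \le 2d+1$. We use the following known facts, in which $\leftrightarrow$ denotes connection by open edges and $\partial\Lambda_r = \Lambda_r \setminus \Lambda_{r-1}$.

\begin{theorem}
\label{t:inputs}
Consider the metric graph model at level $0$.
\begin{enumerate}
\item[(a)] \cite{lup16} All clusters are finite. They are distributed as the clusters of a Poisson soup of Brownian loops on the metric graph. Given $|f|$ and the edge states, the signs of $f$ on distinct clusters are independent and uniform. Moreover
\[ \P[x \leftrightarrow y] = \tfrac{2}{\pi} \arcsin\big( G(x-y)/G(0) \big). \]
\item[(b)] \cite{dpr22,dpr23} For $t \ge 1$, $\P[\Gamma > t] = \Theta(t^{-1/2})$.
\item[(c)] \cite{cd23,cd24} For $r \ge 1$, $\P[0 \leftrightarrow \partial\Lambda_r] \le C r^{-\rho}$, where $\rho = \min\{d/2 - 1, 2\}$ if $d \ne 6$. If $d = 6$ this holds for every $\rho < 2$, with $C$ depending on $\rho$.
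\item[(d)] \cite{cd24} If $d \le 5$ then $\P[\Lambda_n \leftrightarrow \partial\Lambda_r] \le C (n/r)^{d/2-1}$ for $1 \le n < r$.
\end{enumerate}
\end{theorem}

The next formula is a form of one in \cite{dpr23}. We include its short proof.

\begin{lemma}
\label{l:laplace}
For every finite $K \subset \Z^d$ and $\ell \in \R$,
\[ \P[C_0(\ell) = K] = \E\big[ e^{-\ell^2 \Gamma/2} ; C_0(0) = K \big]. \]
\end{lemma}

\begin{proof}
Let $B$ be a box containing $\overline{K}$ in its interior. By Lemma \ref{l:shift} the left side equals
\[ \E\big[ \exp\big( -\ell M_B - \tfrac12 \ell^2 \capa(B) \big) ; C_0(0) = K \big]. \]
Condition on $\mathcal{K}$. By the strong Markov property \cite{lup16}, the field outside $\mathcal{K}$ is a GFF with zero boundary values. So $M_B$ is conditionally a centred Gaussian variable. By \eqref{e:eq}, killing the Brownian motion on $\mathcal{K}$ lowers the variance of $M_B$ by
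\[ \sum_{x \in B} e_B(x) \, \mathbf{P}_x[\text{Brownian motion hits } \mathcal{K}], \]
which equals $\Gamma$ by the sweeping identity. The conditional variance of $M_B$ is thus $\capa(B) - \Gamma$, and the exponential has conditional mean $e^{-\ell^2\Gamma/2}$.
\end{proof}

For the rest of this section $C_0$ denotes $C_0(0)$. Summing over $K$ in Lemma \ref{l:laplace} gives
\begin{equation}
\label{e:laplace}
\tmu(\ell) = \E\big[ |C_0|^{-1} e^{-\ell^2\Gamma/2} \big],
\end{equation}
and $\tmu_j(\ell)$ is the same expectation restricted to clusters of scale $j$. The first two derivatives of $e^{-\ell^2\Gamma/2}$ are bounded in absolute value by $|\ell|\Gamma$ and $\Gamma$ respectively. By \eqref{e:gamma} and dominated convergence, $\tmu$ is twice continuously differentiable and the series $\sum_j \tmu_j$ may be differentiated twice term by term. Moreover
\begin{equation}
\label{e:derivs}
\tmu'(\ell) = -\ell\, \E\big[ \Gamma |C_0|^{-1} e^{-\ell^2\Gamma/2} \big], \qquad \tmu''(0) = -\kappa, \qquad |\tmu_j''(\ell)| \le C p_j(0).
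\end{equation}
Lemmas \ref{l:cap} and \ref{l:laplace} also give
\begin{equation}
\label{e:pj}
p_j(\ell) \le p_j(0) \exp\big( -c \ell^2 2^j/(j+1) \big).
\end{equation}

\subsection{Counting large critical clusters}

\begin{lemma}
\label{l:bounded}
In the metric graph model with $\ell = 0$ and $d \le 5$, we have $a_j \le C$ for all $j$.
\end{lemma}

\begin{proof}
We may assume that $r = 2^j$ is large. By Theorem \ref{t:inputs}(d) there is an $\eps = \eps(d) \in (0,1/8)$ such that, with $n = \lfloor \eps r \rfloor$,
\[ \P[\Lambda_n \leftrightarrow \partial\Lambda_{r/4}] \le 1/2. \]
Let $X$ be the number of clusters that meet both $\Lambda_n$ and $\partial\Lambda_{r/4}$. In the loop soup, reveal the clusters of the points of $\Lambda_n$ one at a time. At any stage, the unrevealed loops form a loop soup in the complement of the revealed clusters. This can be completed to a loop soup on the whole metric graph by adding loops. So the conditional probability of finding a further crossing cluster is at most $1/2$. Hence $\P[X \ge k] \le 2^{-k}$, and $\|X\| \le C$.

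Cover $T_0$ by a bounded number of boxes $x + \Lambda_n$. Every cluster contributes at most $1$ to $F_0$, and a cluster of scale $j$ that meets $x + \Lambda_n$ also meets $x + \partial\Lambda_{r/4}$. Thus $F_0$ is at most a sum of boundedly many translates of $X$.
\end{proof}

\begin{proposition}
\label{p:tail}
Let $n(t) = \E[ |C_0|^{-1} ; \Gamma > t ]$ and $\theta = \max\{ d/(d-2), 3/2 \}$. If $d \neq 6$ then $n(t) = \Theta(t^{-\theta})$ for $t \ge 1$. If $d = 6$ then $n(t) = t^{-3/2 + o(1)}$ as $t \to \infty$.
\end{proposition}

\begin{proof}
In every dimension, \eqref{e:gamma} and Theorem \ref{t:inputs}(b) give
\[ n(t) \le C t^{-1} \P[\Gamma > t] \le C t^{-3/2}. \]
If $d \le 5$ then $\tmu_j(0) = 2^{-jd} \E[F_0] \le C 2^{-jd}$, by Lemma \ref{l:bounded}. When $C_0$ has scale $j$ we have $\Gamma \le C 2^{j(d-2)}$. Therefore
\[ n(t) \le \sum_{2^{j(d-2)} \ge ct} \tmu_j(0) \le C t^{-d/(d-2)}. \]

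For the lower bound, take $\rho$ from Theorem \ref{t:inputs}(c) and let $r = \lceil \lambda t^{1/(2\rho)} \rceil$. If $\lambda$ is a large enough constant, parts (b) and (c) show that the event $A = \{ \Gamma > t, \ C_0 \subset \Lambda_r \}$ has probability at least $c t^{-1/2}$. By the Cauchy--Schwarz inequality and part (a),
\[ c t^{-1} \le \E\big[ |C_0|^{-1} ; A \big] \, \E\big[ |C_0| ; A \big] \le n(t) \sum_{x \in \Lambda_r} \P[0 \leftrightarrow x] \le C r^2 n(t). \]
So $n(t) \ge c t^{-1-1/\rho}$. If $d \neq 6$ then $1 + 1/\rho = \theta$. If $d = 6$ the constants depend on $\rho$, which can be taken arbitrarily close to $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sing}]
We have already seen that $\tmu$ is twice continuously differentiable. For $m \ge 0$ and $s \ge 0$ let
\[ \psi_m(s) = (-1)^{m+1} \Big( e^{-s} - \sum_{k=0}^m \frac{(-s)^k}{k!} \Big). \]
Take $m = 2$ if $d = 3$, and $m = 1$ otherwise. Then $\psi_m' = \psi_{m-1}$ and $\psi_{m-1}(s) = \Theta(\min\{ s^m, s^{m-1} \})$. Since $m < \theta$, Proposition \ref{p:tail} shows that $\E[\Gamma^m/|C_0|]$ is finite. With $u = \ell^2/2$, \eqref{e:laplace} and Fubini's theorem give
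\[ \tmu(\ell) = \sum_{k=0}^m \frac{(-u)^k}{k!} \E\big[ \Gamma^k/|C_0| \big] + (-1)^{m+1} \int_0^\infty u \, \psi_{m-1}(ut) \, n(t) \, dt. \]
The integral is comparable to
\[ u^{m+1} \int_0^{1/u} t^m n(t) \, dt + u^m \int_{1/u}^\infty t^{m-1} n(t) \, dt. \]
We now insert Proposition \ref{p:tail}. For $d = 3,4$ we have $\theta = m+1$, and this expression is $\Theta(u^\theta \log(1/u))$. For $d = 5$ and $d \ge 7$ we have $m < \theta < m+1$, and it is $\Theta(u^\theta)$. For $d = 6$ it is $u^{3/2+o(1)}$. These are the stated asymptotics. None of them is compatible with the Taylor expansion of a smooth even function.
\end{proof}

\medskip
\section{Variance bounds in high dimension}
\label{s:var}

In this section we consider the metric graph model at level $0$. For $d \ge 5$ the term $W_R$ no longer dominates. We show that large clusters make a small contribution to the variance, and that the total variance is at least of the order of the volume.

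\begin{proposition}
\label{p:hightail}
Let $d \ge 5$. There is a sequence $\eps_J \to 0$ such that, for all $J, R \ge 1$,
\[ \Var\Big[ \sum_{j \ge J} \tN_{R,j}(0) \Big] \le \eps_J R^d. \]
\end{proposition}

\begin{proof}
Call the sum $X$. It is a function of the states $\omega_e \in \{0,1\}$ of the edges in $\Lambda_R$. Let $\Delta_e$ be the value of $X$ with $e$ open minus its value with $e$ closed. Then $|\Delta_e| \le 2$. On the event $A_e = \{\omega_e = 0, \Delta_e \ne 0\}$, one endpoint of $e$ lies in a cluster of scale at least $J-1$. Therefore
\[ \P[A_e] \le \pi_J := 2 \sum_{j \ge J-1} p_j(0), \]
and $\pi_J \to 0$. The Efron--Stein inequality, applied conditionally on $f$, gives
\begin{equation}
\label{e:es}
\E\big[ \Var[X \,|\, f] \big] \le \sum_{e \subset \Lambda_R} \E\big[ \Delta_e^2 ; \omega_e = 0 \big] \le C \pi_J R^d.
\end{equation}

It remains to treat $\Phi(f) = \E[X \,|\, f]$. This function is bounded and locally Lipschitz, and its gradient grows at most linearly. Let $s_x$ be the sign of $f(x)$. For $e = xy$, \eqref{e:pe} shows that almost everywhere
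\[ \frac{\partial q_e}{\partial f(x)} = \frac{1}{2d} (1 - q_e) \, |f(y)| \, (s_x + s_y). \]
Hence $\partial_x \Phi = \E[\eta_x \,|\, f]$, where
\[ \eta_x = \frac{1}{2d} \sum_{y \sim x} |f(y)| \, (s_x + s_y) \, \Delta_{xy} \, \id_{\omega_{xy} = 0}. \]
The Gaussian Poincar\'e inequality, followed by Jensen's inequality for the positive definite form defined by $G$, gives
\begin{equation}
\label{e:poincare}
\Var[\Phi] \le \sum_{x,x' \in \Lambda_R} G(x-x') \, \E[\partial_x \Phi \, \partial_{x'} \Phi] \le \sum_{x,x' \in \Lambda_R} G(x-x') \, \E[\eta_x \eta_{x'}].
\end{equation}

By Theorem \ref{t:inputs}(a), the conditional mean of $s_u s_v$ given $|f|$ and $\omega$ is $\id_{u \leftrightarrow v}$. So $|\E[\eta_x \eta_{x'}]|$ is bounded by a constant times a sum of boundedly many terms
\[ \E\big[ |f(y) f(y')| \, ; \, u \leftrightarrow v, \ A_{xy} \big], \]
in which $y \sim x$, $y' \sim x'$, $u \in \{x,y\}$ and $v \in \{x',y'\}$. By H\"older's inequality and the formula for $\P[u \leftrightarrow v]$, each term is at most $C G(x-x')^{9/10} \pi_J^{1/20}$. Since $G^{19/10}$ is summable for $d \ge 5$, \eqref{e:poincare} yields $\Var[\Phi] \le C \pi_J^{1/20} R^d$. Adding \eqref{e:es} completes the proof.
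\end{proof}

\begin{proposition}
\label{p:lower}
For all $R \ge 1$, $\Var[\tN_R(0)] \ge c R^d$.
\end{proposition}

\begin{proof}
Let $g_e(u) = \E[\tN_R(0) \,|\, U_e = u]$. As the variables $U_e$ are independent, Bessel's inequality gives
\[ \Var[\tN_R(0)] \ge \sum_e \Var[g_e(U_e)]. \]
Let $e = xy$ with $x \in \Lambda_{R-1}$. Opening $e$ never increases the count. It decreases the count by one if all other edges at $x$ are closed. Hence, for $u < 1/4$ and $u' > 3/4$,
\[ g_e(u') - g_e(u) \ge \P\big[ 1/4 < q_e < 3/4, \text{ all other edges at $x$ are closed} \big] \ge c. \]
So $\Var[g_e(U_e)] \ge c$ for each such edge.
\end{proof}

\medskip
\section{Proof of the main results}
\label{s:main}

\begin{proof}[Proof of Theorems \ref{t:lattice} and \ref{t:varlattice}]
Let $d = 3$. The regularity of $\mu$ is Proposition \ref{p:c2}. By \eqref{e:vr}, \eqref{e:aj} and \eqref{e:muj},
\[ b_j \le C 4^j \sqrt{p_j} \qquad \text{and} \qquad |\mu_j'| \le C 2^{-j/2} \sqrt{p_j}. \]
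Since $4^j = 16 R^2 L_j^{-2}$, the estimate \eqref{e:master} becomes
\begin{equation}
\label{e:d3}
\frac{\|\mathcal{R}_R(\ell)\|}{R^2} \le C \sum_{2^j \le 2R} \sqrt{p_j} \Big( \frac{\log L_j}{L_j} \Big)^{1/2} + C \sum_{2^j > 2R} \sqrt{p_j} \Big( \frac{R}{2^j} \Big)^{1/2} + C \sum_{2^j > 2R} |\mu_j''|.
\end{equation}
The coefficients of $\sqrt{p_j}$ in the first two sums have a total that is bounded uniformly in $R$. For each fixed $j$ the coefficient tends to zero as $R \to \infty$. Since $p_j \to 0$, both sums tend to zero. The third sum tends to zero by \eqref{e:c2}. This proves \eqref{e:expansion}.

If $\mu'(\ell) \ne 0$, then $N_R(\ell) - \E[N_R(\ell)]$ is within $O(R^2)$ in $L^2$ of the Gaussian variable $-\mu'(\ell) S_R$, whose norm has order $R^{5/2}$. If $\mu'(\ell) = 0$, it is within $o(R^2)$ of $\frac12 \mu''(\ell) W_R$. The variance asymptotics and the limit laws now follow from \eqref{e:vr} and Lemma \ref{l:sw}.

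To treat $N_R^\pm$, we count only clusters on the appropriate side of $\ell$ in Section \ref{s:scale} and in Proposition \ref{p:c2}. Every step remains valid, apart from the removal of the logarithm at $\ell = 0$, which was not used above.

Finally, differentiating \eqref{e:tilt} once for the clusters of $\{f < \ell_c\}$ gives
\[ (\mu^-)'(\ell_c) = - \sum_{j \ge 0} \E\big[ M / |C_0| \, ; \, f(0) < \ell_c, \ C_0 \text{ has scale } j \big]. \]
The equilibrium measure of $\overline{C_0}$ is supported on $\overline{C_0} \setminus C_0$. On the events in this sum, $f \ge \ell_c > 0$ on that set, and so $M > 0$. Therefore $(\mu^-)'(\ell_c) < 0$. As $\mu = \mu^+ + \mu^-$, the derivatives $\mu'(\ell_c)$ and $(\mu^+)'(\ell_c)$ cannot both vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:window}]
The bound \eqref{e:d3} also holds in the metric graph model. By \eqref{e:derivs} and \eqref{e:pj}, its right side tends to zero uniformly in $\ell$. Also $R^{1/2} \tmu'(\ell_R) \to -\kappa\lambda$ and $\tmu''(\ell_R) \to -\kappa$. Hence
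\[ R^{-2} \big( \tN_R(\ell_R) - \E[\tN_R(\ell_R)] \big) - \kappa \big( \lambda R^{-5/2} S_R - \tfrac12 R^{-2} W_R \big) \to 0 \]
in $L^2$, and we conclude by Lemma \ref{l:sw}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:metric} and \ref{t:varmetric}]
There are three cases.

\smallskip
\noindent\textbf{Case (1): $\ell \neq 0$.} Here constants may depend on $\ell$. By \eqref{e:aj}, \eqref{e:muj} and \eqref{e:pj}, the numbers $b_j$, $\tmu_j'$ and $\tmu_j''$ decay faster than any power of $2^{-j}$. So \eqref{e:master} gives
\[ \|\mathcal{R}_R(\ell)\|^2 \le C R^d \log(2R). \]
Since $V_R = o(R^{d+2})$, the centred count is within $o(R^{(d+2)/2})$ in $L^2$ of the Gaussian variable $-\tmu'(\ell) S_R$. By \eqref{e:derivs} we have $\tmu'(\ell) \ne 0$, and both claims follow.

\smallskip
\noindent\textbf{Case (2): $\ell = 0$ and $d \in \{3,4\}$.} Lemma \ref{l:bounded}, \eqref{e:vr} and \eqref{e:muj} give $b_j \le C \sqrt{j+1}$ and $|\tmu_j''| \le C 4^{-j}$, while $\tmu_j' = 0$. We apply \eqref{e:master} without the logarithms and obtain
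\[ \big\| \tN_R(0) - \E[\tN_R(0)] + \tfrac12 \kappa W_R \big\| \le C R^{d/2}. \]
In both dimensions $R^d = o(V_R)$, and $\kappa > 0$. Thus $\Var[\tN_R(0)] \sim \frac14 \kappa^2 V_R$, and the normalised count has the same limit as $-W_R/\sqrt{V_R}$. By Lemma \ref{l:sw} this limit is $-Z'$ if $d = 3$, and is standard Gaussian if $d = 4$.

\smallskip
\noindent\textbf{Case (3): $\ell = 0$ and $d \ge 5$.} Fix $J$, and let $g_x = |C_x|^{-1} \id_{C_x \text{ has scale less than } J}$. Then
\[ \sum_{j < J} \tN_{R,j}(0) = \sum_{x \in \Lambda_R} g_x - \sum_{x \in \Lambda_R} g_x \id_{C_x \not\subset \Lambda_{R-1}}. \]
Each summand is bounded, even, and measurable with respect to $\mathcal{F}_{x + \Lambda_{2^J}}$. Only points within distance $2^J$ of $\partial\Lambda_R$ contribute to the second sum. Since $2d-4 > d$, Proposition \ref{p:cov} shows that this sum has variance at most $C_J R^{d-1}$. By Lemma \ref{l:bm}, the centred version of $R^{-d/2} \sum_{j<J} \tN_{R,j}(0)$ therefore converges in law to $\sigma_{d,J} Z$ for some $\sigma_{d,J} \ge 0$, and its variance converges to $\sigma_{d,J}^2$.

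By Proposition \ref{p:hightail}, these variables approximate $R^{-d/2}(\tN_R(0) - \E[\tN_R(0)])$ in $L^2$ as $J \to \infty$, uniformly in $R$. Hence $\sigma_{d,J}$ converges to a limit $\sigma_d$, and
\[ R^{-d} \, \Var[\tN_R(0)] \to \sigma_d^2, \qquad R^{-d/2} \big( \tN_R(0) - \E[\tN_R(0)] \big) \Longrightarrow \sigma_d Z. \]
Proposition \ref{p:lower} shows that $\sigma_d > 0$.
\end{proof}

\appendix

\section{Limit theorems for local functionals}
\label{a:local}

The results in this appendix are versions of the theorems of Dobrushin--Major \cite{dm79} and Breuer--Major \cite{bm83}. We prove them in the forms used above.

Let $\mathbf{K}$ be the integral operator on $L^2([-1,1]^3)$ with kernel $c_3/|u-v|_2$. It is non-negative and Hilbert--Schmidt. With $I_1$ and $I_2$ the single and double Wiener--It\^o integrals against a white noise on $[-1,1]^3$, define
\[ Y_1 = I_1(\mathbf{K}^{1/2} 1), \qquad Y_2 = I_2(\mathbf{K}). \]
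The third moment of $Y_2$ is $8 \,\mathrm{Tr}(\mathbf{K}^3) > 0$, so $Y_2$ is neither Gaussian nor symmetric.

\begin{lemma}
\label{l:sw}
If $d = 3$ then $(R^{-5/2} S_R, R^{-2} W_R) \Rightarrow (Y_1,Y_2)$, and the second moments converge. If $d = 4$ then $W_R/\sqrt{V_R} \Rightarrow Z$.
\end{lemma}

\begin{proof}
Let $d = 3$. Divide $[-1,1]^3$ into cubes of side $\delta = 2/(2R+1)$, indexed by $\Lambda_R$. The step function equal to $\delta^{-1/2} f(x)$ on the cube with index $x$ is a Gaussian element of $L^2([-1,1]^3)$. Let $\mathbf{K}_R$ be its covariance operator. Diagonalising $\mathbf{K}_R$ shows that
\[ \big( \delta^{5/2} S_R, \, \delta^2 W_R \big) \stackrel{d}{=} \big( I_1(\mathbf{K}_R^{1/2} 1), \, I_2(\mathbf{K}_R) \big). \]
By \eqref{e:g} and dominated convergence, $\mathbf{K}_R \to \mathbf{K}$ in Hilbert--Schmidt norm. Hence $\mathbf{K}_R^{1/2} \to \mathbf{K}^{1/2}$ in operator norm, and the right side converges to $(Y_1,Y_2)$ in $L^2$. Since $\delta R \to 1$, the first claim follows.

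Let $d = 4$. Then $W_R$ has the law of $\sum_i \lambda_i (Z_i^2 - 1)$, where the $Z_i$ are independent standard Gaussians and the $\lambda_i$ are the eigenvalues of $(G(x-y))_{x,y \in \Lambda_R}$. The largest eigenvalue is at most the largest row sum, which is $O(R^2) = o(\sqrt{V_R})$. Lyapunov's central limit theorem now applies.
\end{proof}

\begin{lemma}
\label{l:bm}
Let $d \ge 5$ and $r \ge 1$. Let $g_0 \in L^2(\mathcal{F}_{\Lambda_r})$ be even, and let $g_x$ be its translate by $x$. Then $\sigma^2 = 2^d \sum_x \Cov[g_0,g_x]$ is finite, and $R^{-d/2} \sum_{x \in \Lambda_R} (g_x - \E[g_x])$ converges in law to $\sigma Z$, with variance converging to $\sigma^2$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:cov} the covariances are absolutely summable, which gives the statement about the variance. Applied to $\sum_{n > m} Q_n g_0$, the same proposition shows that the chaoses of order above $m$ contribute at most $C_r \sum_{n > m} \|Q_n g_0\|^2$ to the normalised variance. So we may assume that $g_0$ has finitely many chaos components, all of even order.

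By the fourth moment theorem and its multivariate version \cite[Theorems 5.2.7 and 6.2.3]{np12}, it is enough to prove the following for each $n \ge 2$: the contractions of orders $1,\dots,n-1$ of the kernel of $\sum_{x \in \Lambda_R} Q_n g_x$ with itself have squared norm $o(R^{2d})$.

Let $\varrho$ be the matrix with entries $\varrho_{xy} = (1+|x-y|)^{2-d} \le 1$, for $x,y \in \Lambda_R$. The kernel of $Q_n g_0$ is a finite combination of tensor products of the variables generating $\mathcal{F}_{\Lambda_r}$. Each squared norm is therefore at most a constant, depending on $g_0$ and $n$, times
\[ \sum_{x,y,z,w \in \Lambda_R} \varrho_{xy} \varrho_{yz} \varrho_{zw} \varrho_{wx} = \mathrm{Tr}(\varrho^4) \le \|\varrho\|_{\mathrm{op}}^2 \, \mathrm{Tr}(\varrho^2) \le C R^{4+d}. \]
This is $o(R^{2d})$ because $d \ge 5$.
\end{proof}

\end{document}
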